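\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ha}[1]{\langle#1\rangle}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Tbb{\mathbb T}
\def\Acr{\mathscr A}
\def\Dc{\mathcal D}
\def\Dres{\mathcal D_{\mathrm{res}}}
\def\Oc{\mathcal O}
\def\HUV{\mathcal H_{\mathrm{UV}}}
\def\HIR{\mathcal H_{\mathrm{IR}}}
\def\Ic{\mathcal I}
\def\Cf{\mathfrak C}
\def\Prm{\mathrm P}
\def\Qrm{\mathrm Q}
\def\La{\Lambda}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\bPsi{\mathbf\Psi}
\def\be{\mathbf e}
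\def\Ad{\operatorname{Ad}}
\def\Ab{\operatorname{Ab}}
\def\CT{\operatorname{CT}}
\def\Tr{\operatorname{Tr}}
\def\val{\operatorname{val}}
\def\eu{\mathrm{eu}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title[Coulomb branches and the infrared formula]{$K$-theoretic Coulomb branches and the infrared formula for Schur indices of line defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any connected reductive group $G$ and any representation $N$, we prove the C\'ordova--Gaiotto--Shao formula, which expresses the Schur index of every element of the quantized $K$-theoretic Coulomb branch algebra $\Acr_{G,N}$ through the spectrum generator of an explicit cluster seed. We deduce it from a $q$-adic unitary equivalence between the ultraviolet and infrared Schur quantizations, predicted by Ambrosino and Gaiotto. We also compute the spectrum generator in closed form.
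\end{abstract}

\maketitle

\section{Introduction}

A connected complex reductive group $G$ and a representation $N$ define a $4d$ $\mathcal N=2$ gauge theory. Its line defects are modelled by the quantized $K$-theoretic Coulomb branch algebra $\Acr_{G,N}$ of Braverman, Finkelberg, and Nakajima~\cite{BFN18}. When $(G,N)$ comes from a quiver $\Gamma$ without 1-cycles, Schrader and Shapiro~\cite{SS19} identified this algebra with the universally Laurent algebra of a cluster seed $\Pi_\Gamma$. They found the Donaldson--Thomas transformation of the seed, and conjectured that $\Pi_\Gamma$ is the BPS quiver of the theory.

Physics predicts that the BPS quiver determines more than the algebra. Write $a\in\Acr_{G,N}$ as a $q$-difference operator on a maximal torus, and let $h_0(w)$ be the coefficient of the trivial shift. The \emph{Schur index} of $a$ is
\begin{equation}\label{eq:UV}
\Ic(a)=\frac{(q^2;q^2)^{2r}}{|W|}\,\CT\left(h_0(w)\,
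\frac{\prod_{\alpha\in\Delta}(w^\alpha;q^2)(q^2w^\alpha;q^2)}{\prod_{\chi}(qX_\chi;q^2)(qX_\chi^{-1};q^2)}\right).
\end{equation}
Here $r$ is the rank of $G$, the monomials $X_\chi$ are the weights of $N$ including masses, and $\CT$ is the constant term in the gauge variables. Building on~\cite{CNV10}, C\'ordova and Shao~\cite{CS16} conjectured that $\Ic(1)$ can be read off from the BPS spectrum. C\'ordova, Gaiotto, and Shao~\cite{CGS16} extended the conjecture to all line defects, in the form
\begin{equation}\label{eq:IR}
\Ic(a)=(q^2;q^2)^{2r}\,\CT\big(F(a)\,S\,\sigma(S)\big).
\end{equation}
In this formula $F$ is the embedding into a quantum torus given by a cluster chart, $S$ is the spectrum generator (the total Donaldson--Thomas series) of the BPS quiver, and $\sigma$ inverts all monomials. The right side is an infinite sum whose convergence is part of the conjecture. It cannot in general be seen from a factorization of $S$ into quantum dilogarithms, whose expansion may involve arbitrarily negative powers of $q$. Ambrosino and Gaiotto~\cite{AG25} made the stronger prediction that $a\mapsto F(a)S$ extends to a unitary isomorphism between the Hilbert space defined by the Schur index and $\ell^2$ of the charge lattice.

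We prove these statements for all $G$, all $N$, and all $a\in\Acr_{G,N}$. This is Theorem~\ref{thm:main}. The seed $\Pi_{G,N}$ that we use has two vectors for each simple root of $G$, and one for each Weyl orbit of weights of $N$. For a quiver without 1-cycles it is $\Pi_\Gamma$. Along the way we show that the seed of the pure theory has a Donaldson--Thomas transformation in every Dynkin type (Theorem~\ref{thm:DT}), and we compute the spectrum generator of $\Pi_{G,N}$ (Theorem~\ref{thm:matter}). The latter result also covers seeds without a Donaldson--Thomas transformation, and it confirms the rule for adding matter proposed in~\cite{AG25}.

Let us be precise about the scope. Convergence and unitarity are $q$-adic, as in the formulation of~\cite{CGS16}; we do not treat numerical values of $q$, nor half-hypermultiplets. By the spectrum generator of a seed we mean the total wall-crossing element of its quantum cluster scattering diagram, which is Keller's Donaldson--Thomas series whenever the latter is defined. If the summands of $N$ are minuscule or quasi-minuscule, then up to isolated vertices $\Pi_{G,N}$ is the BPS quiver given by the rule of~\cite{ACC14,CD12}, which attaches one vertex to each irreducible summand. For other $N$ our seed has more vertices, but the first-order term of $S$ still consists of exactly the vertices given by that rule.

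The proof runs as follows. We define $F$ as conjugation by an infinite product of quantum dilogarithms, with one factor for each dyon attached to a simple root. Expanding this product in two opposite directions gives a formula for the Schur norms of cluster monomials in which all powers of $q$ are nonnegative. It shows that these norms tend to $1$ deep inside the cluster chamber. This lets us construct, as limits of products of cluster monomials, an orthonormal basis of the ultraviolet Hilbert space. The coordinates of $a$ in this basis turn out to be the coefficients of $F(a)S$. Convergence and~\eqref{eq:IR} are then Parseval's identity.

Several ingredients come from earlier work. Our residue algebra follows~\cite{GKV97} and~\cite[Section 2]{SS19}; see also~\cite{Kly26}. The description of matter by conjugation with dilogarithms, and its relation to mutations for quivers, are from~\cite{SS19}. The cluster structure of the pure $GL_n$ theory is due to Cautis and Williams~\cite{CW19}. Kato~\cite{Kat20} embedded $\Acr_{G,0}$ into a quantum torus, and Di Francesco and Kedem~\cite{DFK21} related quantum $Q$-systems to difference operators in the classical types. Our estimate is modelled on the fermionic formulas of~\cite{HKOTY99}. The Hilbert space point of view and the expected unitarity of mutations are from~\cite{GT24,AG25}, and the importance of orthonormality modulo $q$ is stressed in~\cite{Gai26}. Formula~\eqref{eq:IR} was tested for gauge theories of small rank in~\cite{CS16,CGS16,AG25}, and the last of these studies the unitary equivalence for $SU(2)$.

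\subsection*{Notations}
We fix a maximal torus $T\subset G$ with Weyl group $W$, weight and coweight lattices $\Prm$ and $\Prm^\vee$, roots $\Delta$, and simple roots $\alpha_i$, $i\in I$. The semigroups generated by the simple roots and coroots are $\Qrm_+$ and $\Qrm^\vee_+$, and $m'\le m$ means $m-m'\in\Qrm_+^\vee$. We put $m_\alpha=\ha{\alpha,m}$,
$$
v=-q,\qquad (x;q^2)=\prod_{n\ge0}(1-q^{2n}x),\qquad \Psi(x)=(qx;q^2)^{-1}=\sum_{n\ge0}\frac{q^nx^n}{(q^2;q^2)_n}.
$$
The variable $q^{1/2}$ of~\cite{CGS16} is our $v$. Algebras are defined over $\Q(q^{1/2})\subset K=\Q(\!(q^{1/2})\!)$. A series with coefficients in $K$ \emph{converges} if their $q$-adic valuations tend to infinity, and its valuation is the least of them. We write $x\equiv x'$ if $\val(x-x')>0$. For the form $\ha{x,x'}=\sum x_\gamma x'_\gamma$ on convergent series we have $\val\ha{x,x}=2\val x$, because a nontrivial sum of rational squares is nonzero.

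\section{Coulomb branches and the Schur pairing}

\subsection{Difference operators}
Equip $\La=\Prm^\vee\oplus\Prm$ with the skew form $((m,n),(m',n'))=\ha{m,n'}-\ha{m',n}$. The quantum torus $\Tbb$ has a basis $\{X_\gamma\}_{\gamma\in\La}$ with
$$
X_\gamma X_{\gamma'}=v^{(\gamma,\gamma')}X_{\gamma+\gamma'}.
$$
Put $D_m=X_{(m,0)}$ and $w^n=X_{(0,n)}$. Then $\Tbb$ lies in the algebra $\Dc$ of finite sums $a=\sum_mh_m(w)D_m$ with rational coefficients, where $D_mf(w)=f(q^{2m}w)D_m$. The \emph{support} of $a$ is $\{m\mid h_m\ne0\}$. Its \emph{symbols} are the functions $a[m](y)=h_m(v^{-m}y)$, so that $X_{(m,n)}$ has symbol $y^n$. Multiplication by $w^n$ on the left multiplies $a[m]$ by $v^{-\ha{m,n}}y^n$, and multiplication on the right multiplies it by $v^{\ha{m,n}}y^n$.

Set $\iota(m)=\sum_{\alpha>0}m_\alpha\alpha$ and $B(m,m')=\ha{\iota(m),m'}$. The form $B$ is symmetric, $W$-invariant, and positive definite on the span of the coroots. We have $\iota(\alpha^\vee)=d_\alpha\alpha$ for positive integers $d_\alpha$, and we write $d_i=d_{\alpha_i}$. The formulas
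$$
\sigma(X_\gamma)=X_{-\gamma},\qquad L(X_{(m,n)})=X_{(m,n+\iota(m))},\qquad
\kappa(X_{(m,n)})=q^{\frac12\sum_{\alpha>0}m_\alpha}X_{(m,n)}
$$
define automorphisms of $\Dc$, and we put $\rho=L\sigma$. Let
$$
C=\prod_{\alpha>0}(q^2w^{-\alpha};q^2),\qquad C'=\prod_{\alpha>0}(w^\alpha;q^2),\qquad \theta=CC'.
$$
Conjugation by any of these products multiplies each $h_m$ by a rational function, so it is an automorphism of $\Dc$. Replacing $x$ by $q^{2k}x$ multiplies $(x;q^2)(q^2/x;q^2)$ by $(-x)^{-k}q^{-k(k-1)}$. It follows that
\begin{equation}\label{eq:L}
L=\kappa^2\circ\Ad_\theta .
\end{equation}
For $a\in\Dc$ we write $a^\natural=C^{-1}\kappa^{-1}(a)\,C$.

\subsection{The residue algebra}
The \emph{root divisors} are $H_{\alpha,k}=\{w^\alpha=q^{2k}\}$, where $\alpha\in\Delta$ and $k\in\Z$. When $\alpha$ and $k$ are fixed we put $\tilde m=s_\alpha(m)-k\alpha^\vee$. On $H_{\alpha,k}$ we then have $s_\alpha(q^{2m}w)=q^{2\tilde m}w$.

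\begin{defn}
Let $\Dres=\Dres(G)$ be the space of $W$-invariant elements of $\Dc$ whose coefficients have no poles outside the root divisors and satisfy, for all $\alpha,k,m$, the condition
\begin{equation}\tag{R}\label{eq:R}
\text{$h_m$ has at most a simple pole along $H_{\alpha,k}$, and $h_m+h_{\tilde m}$ has none.}
\end{equation}
\end{defn}

\begin{lemma}\label{lem:res}
\leavevmode
\begin{enumerate}
\item $\Dres$ is an algebra. It contains the image of $\Acr_{G,0}$ under equivariant localization.
\item Condition~\eqref{eq:R} is preserved when each $h_m$ is multiplied by a function $r_m$ regular along $H_{\alpha,k}$, provided $r_m=r_{\tilde m}$ on $H_{\alpha,k}$. The automorphisms $\sigma$, $L$, $\rho$ restrict to automorphisms of $\Dres$.
\item If $m$ is dominant and is maximal in the support of $a\in\Dres$, then $a^\natural[m]$ is a Laurent polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
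(1) Let $\Oc$ be the ring of rational functions with no poles along root divisors. We claim that $a\in\Dc$ satisfies~\eqref{eq:R} if and only if $a(\Oc^W)\subset\Oc$. Fix a component $Y$ of $H_{\alpha,k}$, with local ring $\Oc_Y$, and consider the maps $\pi_m\colon T\to T/W$, $w\mapsto q^{2m}w$. Only $1$ and $s_\alpha$ fix the identity component of $\ker\alpha$ pointwise. Hence $\pi_m$ and $\pi_{m'}$ agree on $Y$ exactly when $m'\in\{m,\tilde m\}$. If $m\ne\tilde m$, then $T\to T/W$ is \'etale at the generic point of $q^{2m}Y$, and
$$
s_\alpha(q^{2\tilde m}w)=q^{2m}w\cdot\alpha^\vee(q^{2k}w^{-\alpha}),
$$
so $\pi_m$ and $\pi_{\tilde m}$ differ on the first-order neighbourhood of $Y$. Let $m$ range over a finite set stable under $m\mapsto\tilde m$. By the Chinese remainder theorem, the $\Oc_Y$-span of the tuples $(f(q^{2m}w))_m$, $f\in\Oc^W$, consists of all $(c_m)$ with $c_m=c_{\tilde m}$ on $Y$. The claim follows, and it implies that $\Dres$ is an algebra.

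The $T$-equivariant $K$-theory of the affine Grassmannian is spanned by Schubert classes. These act by compositions of affine Demazure operators and elements of the extended affine Weyl group~\cite{KK90}. Such operators preserve $\Oc$ and have poles only along root divisors, which gives the second assertion.

(2) The first statement is immediate. For $L^{\pm1}$ take $r_m=(v^{B(m,m)}w^{\iota(m)})^{\pm1}$. With $j=m_\alpha+k$ we have $B(\tilde m,\tilde m)=B(m,m)+2jkd_\alpha$ and $\iota(\tilde m)=\iota(m)-jd_\alpha\alpha$, so $r_m=r_{\tilde m}$ on $H_{\alpha,k}$. The map $\sigma$ is induced by inversion on $T$, which preserves $\Oc^W$.

(3) Let $\alpha>0$. If $k\le-m_\alpha$ then $\tilde m\ge m$. If $k>0$ then $\tilde m$ is conjugate to $m+k\alpha^\vee>m$. In both cases~\eqref{eq:R} and maximality show that $h_m$ is regular along $H_{\alpha,k}$. So the denominator of $h_m$ divides $\prod_{\alpha>0}\prod_{j=0}^{m_\alpha-1}(1-q^{-2j}w^{-\alpha})$. Conjugation by $C^{-1}$ multiplies $h_m$ by this product.
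\end{proof}

\subsection{The Schur pairing}
For a dominant coweight $m$, let $W_m$ be its stabilizer and $V_m=\prod_{\alpha>0,\,m_\alpha=0}(1-y^\alpha)$. For a $W_m$-antidominant weight $n$, let $\chi^m_n$ be the irreducible character of the centralizer of $m$ with lowest weight $n$, and put $\chi_n=\chi^0_n$. We regard $\be_{m,n}=V_m\chi_n^m(y)$ as a symbol of degree $m$. Let $\HUV$ be the space of convergent $K$-linear combinations of the $\be_{m,n}$. By the Weyl character formula, these vectors are orthonormal for the form
$$
\ha{x,x'}=\sum_{m\text{ dominant}}|W_m|^{-1}\CT\big(x[m](y)\,x'[m](y^{-1})\big).
$$
For $a\in\Dres$, let $\Phi(a)$ be the collection of symbols of $\kappa^{-1}(a)\theta=Ca^\natural C'$ at dominant $m$:
\begin{equation}\label{eq:Phi}
\Phi(a)[m]=a^\natural[m]\prod_{\alpha>0}(q^2v^{m_\alpha}y^{-\alpha};q^2)(v^{m_\alpha}y^\alpha;q^2).
\end{equation}

\begin{lemma}\label{lem:adj}
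We have $\Phi(a)\in\HUV$, and the form $\ha{a,b}=\ha{\Phi(a),\Phi(b)}$ on $\Dres$ satisfies
\begin{equation}\label{eq:adj}
\ha{ca,b}=\ha{a,b\rho(c)}.
\end{equation}
\end{lemma}

\begin{proof}
The product $\theta$ vanishes on every root divisor, and shifts multiply it by monomials. So each symbol of $x=\kappa^{-1}(a)\theta$ is entire, in the sense that the valuations of its coefficients grow faster than linearly. From $W$-invariance of $a$ and $\theta(s_iw)=-w^{-\alpha_i}\theta(w)$ we get
$$
x[s_im](s_iy)=-(-1)^{m_{\alpha_i}}y^{-\alpha_i}x[m](y).
$$
For dominant $m$ this says that $x[m]/V_m$ is $W_m$-invariant, so $\Phi(a)\in\HUV$. It also shows that all coweights in one $W$-orbit contribute equally to $\CT(x\sigma(x'))$, where $x'=\kappa^{-1}(b)\theta$. Hence $\ha{a,b}=|W|^{-1}\CT(x\sigma(x'))$.

By~\eqref{eq:L} we have $x\sigma(x')=\kappa^{-1}(a\rho(b))\,\theta\sigma(\theta)$. Therefore $\ha{a,b}=\Tr(a\rho(b))$, where $\Tr(a)=|W|^{-1}\CT(h_0\theta\sigma(\theta))$. Since the form is symmetric, $\Tr\circ\rho=\Tr$ and
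$$
\ha{ca,b}=\ha{c,\rho^{-1}(a\rho(b))}=\Tr\big(\rho^{-1}(a\rho(b))\rho(c)\big)=\Tr\big(a\rho(b)\rho^2(c)\big)=\ha{a,b\rho(c)}.\qedhere
$$
\end{proof}

\subsection{Matter}
Let $T_F$ be a torus acting on $N$, commuting with $G$ and containing the scalars. The weights of $T\times T_F$ in $N$, counted with multiplicity, split into $W$-orbits indexed by a finite set $\Sigma$. So the monomials $X_\chi$ are the $z_\ell w^\nu$ with $\ell\in\Sigma$ and $\nu\in W\mu_\ell$, where $\mu_\ell$ is antidominant and $z_\ell$ is a character of $T_F$. We also allow \emph{generic masses}, meaning that $T_F$ is replaced by $(\mathbb C^\times)^\Sigma$ and the $z_\ell$ are independent. We write $\Dres[z^{\pm1}]$ for the extension of scalars to Laurent polynomials on $T_F$, and let $\sigma$ and $\rho$ invert the masses. Put
$$
\bPsi_N=\prod_\chi\Psi(X_\chi),\qquad \eu_m=\prod_{\ha{\chi,m}<0}\;\prod_{k=1}^{-\ha{\chi,m}}(1-q^{2k-1}X_\chi^{-1}).
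$$
Let $\Dres^N$ be the space of $a\in\Dres[z^{\pm1}]$ such that each $h_m/\eu_m$ has no poles outside the root divisors. We use two standard properties of localization; see~\cite[Sections 5 and 6]{BFN18} and, for these conventions, \cite[Section 2]{SS19}.
\begin{itemize}
\item The algebra $\Acr_{G,N}$, taken equivariantly for $T_F$, embeds into $\Dres^N$.
\item Let $m$ be dominant and let $f$ be a $W_m$-invariant integral Laurent polynomial in $w,z$. Then some $a\in\Acr_{G,N}$ has only coweights $m'\le m$ in its support, and the coefficient of $D_m$ in $a^\natural$ is $f\,\eu_m$ up to a nonzero scalar.
\end{itemize}
The identity $\Psi(q^2x)=(1-qx)\Psi(x)$ and Lemma~\ref{lem:res}(2) give
\begin{equation}\label{eq:conjN}
\bPsi_N^{-1}a\bPsi_N\in\Dres[z^{\pm1}]\qquad\text{for }a\in\Dres^N.
\end{equation}

Let $\HUV^F$ be the space of convergent series in the $z^\zeta\be_{m,n}$. We extend the pairing to it linearly in the first argument, inverting the masses in the second. For $a\in\Dres^N$ put $\Phi_N(a)=\Phi(a\bPsi_N)$, which is a priori a formal series in the $z_\ell$.

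\begin{lemma}\label{lem:matter}
We have $\Phi_N(a)\in\HUV^F$ and $\Ic(a)=(q^2;q^2)^{2r}\ha{\Phi_N(a),\Phi_N(1)}$. The $K$-span of $\Phi_N(\Acr_{G,N})$ is dense in $\HUV^F$.
\end{lemma}

\begin{proof}
Right multiplication by $\bPsi_N$ multiplies the symbol at $m$ by $\prod_\chi\Psi(v^{\ha{\chi,m}}X_\chi)$, with $y$ in place of $w$. For $j\ge0$ the numbers $c_n=q^{2n+1}v^{-j}$, $0\le n<j$, are permuted by inversion and have product $(-1)^j$. Thus
\begin{equation}\label{eq:cancel}
\Psi(v^{-j}x)\prod_n(1-c_nx)=\Psi(v^jx),\qquad \prod_n(1-c_nx)=x^j\prod_n(1-c_nx^{-1}).
\end{equation}
So the symbol of $\eu_mD_m\bPsi_N$ is a monomial times $\prod_\chi\Psi(v^{|\ha{\chi,m}|}X_\chi)$, which is a convergent series $\equiv1$. This proves convergence. The formula for $\Ic(a)$ is~\eqref{eq:UV}, since $\Phi_N(1)$ has degree $m=0$.

For the element $a$ attached above to $m$ and $f$, formula~\eqref{eq:Phi} shows that $\Phi_N(a)[m]$ is $V_m\,f(v^{-m}y)$ times a fixed invertible $W_m$-invariant convergent series, up to a scalar. These span a dense subspace in degree $m$. Density follows by induction on $m$.
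\end{proof}

\section{Spectrum generators of cluster seeds}

In this section we work in the quantum torus of an arbitrary lattice with an integral skew form.

\subsection{Seeds and mutations}
A \emph{seed} $\Pi$ is a finite linearly independent subset of the lattice, and $\La^+_\Pi$ is the semigroup that it generates. The mutation at $e\in\Pi$ with sign $\eps$ is
$$
\mu_e^\eps(\Pi)=\{-e\}\cup\big\{e'+\max(0,\eps(e',e))\,e\;\big|\;e'\in\Pi,\ e'\ne e\big\},
$$
and we attach to it the factor $\Psi(X_{\eps e})^\eps$. The two signs differ by the isometry $T_e(\gamma)=\gamma+(\gamma,e)e$:
\begin{equation}\label{eq:signs}
T_e(\mu_e^-\Pi)=\mu_e^+\Pi,\qquad \Ad_{\Psi(X_{-e})^{-1}}=\Ad_{\Psi(X_e)}\circ T_e .
\end{equation}
By sign coherence~\cite{DWZ10}, every sequence of mutation directions admits a unique choice of signs for which all vectors $f_j=\eps_je_j$ lie in $\La_\Pi^+$. The sequence is a \emph{Donaldson--Thomas transformation} if with these signs it ends at $-\Pi$.

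The series supported on $\La^+_\Pi$ with constant term $1$ form a group. Given $0\ne\gamma\in\La^+_\Pi$, each element factors uniquely as $s_+s_0s_-$, where the nonconstant monomials $X_\delta$ of the three factors satisfy $(\delta,\gamma)>0$, $(\delta,\gamma)=0$, and $(\delta,\gamma)<0$ respectively.

\begin{defn}\label{def:S}
The \emph{spectrum generator} $S_\Pi$ is the element such that, for every $\gamma$, the coefficient of $X_\gamma$ in $\log s_0$ equals its coefficient in $\sum_{e\in\Pi}\log\Psi(X_e)$.
\end{defn}

These conditions determine the coefficients of $S_\Pi$ recursively. By~\cite{KS14} and~\cite[Theorem 1.21]{GHKK18}, $S_\Pi$ is the product of the walls of the quantum cluster scattering diagram along a path from the positive to the negative chamber. We need two known properties.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item If $\Pi'=\mu_e^+\Pi$, then $\Psi(X_e)^{-1}S_\Pi=S_{\Pi'}\Psi(X_{-e})^{-1}$. In particular, this series is supported on $\La^+_\Pi\cap\La^+_{\Pi'}$.
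\item For a Donaldson--Thomas transformation of $\Pi$ we have $S_\Pi=\Psi(X_{f_1})^{\eps_1}\cdots\Psi(X_{f_n})^{\eps_n}$.
\end{enumerate}
\end{theorem}

Part (1) is the mutation invariance of scattering diagrams, \cite[Theorem 1.24]{GHKK18} and \cite[Appendix A]{DM21}. Both sides are the product of walls along a path in the half-space on which mutation acts trivially. Part (2) computes $S_\Pi$ along a path through cluster chambers; see~\cite{GHKK18,Kel17,Mou19}.

\subsection{Mutations act unitarily}
We identify a series $\sum_jc_jX_{\gamma+je}$ on a line $\gamma+\Z e$ with $\sum_jc_j\xi^j$.

\begin{prop}\label{prop:mut}
Let $x,y$ be Laurent polynomials with $xS_\Pi=S_\Pi y$, and let $\Pi'=\mu^+_e\Pi$. Then
$$
x'=\Psi(X_e)^{-1}x\Psi(X_e)\qquad\text{and}\qquad y'=\Psi(X_{-e})^{-1}y\Psi(X_{-e})
$$
are Laurent polynomials, and $x'S_{\Pi'}=S_{\Pi'}y'$. On each line $\gamma+\Z e$, with $k=(e,\gamma)$, there is a Laurent polynomial $p$ such that
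\begin{equation}\label{eq:line}
xS_\Pi=p(\xi)\Psi(v^{|k|}\xi),\qquad x'S_{\Pi'}=\xi^{\max(0,-k)}p(\xi)\Psi(v^{|k|}\xi^{-1}).
\end{equation}
Consequently, the passage from $xS_\Pi$ to $x'S_{\Pi'}$ preserves convergence and pairings. If the coefficients of $xS_\Pi$ have nonnegative valuation, the same holds for $x'S_{\Pi'}$, and modulo $q^{1/2}$ the coefficients are merely permuted.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:known}(1) to $\Pi$ and to $\mu_e^-\Pi$. It gives $S_\Pi=\Psi(X_e)S^\flat=S^\sharp\Psi(X_e)$. Each of $S^\flat$, $S^\sharp$ is supported on the intersection of two pointed cones, one containing $e$ and the other $-e$. Such an intersection meets each line in a finite set.

Therefore $x'=S^\flat y(S^\flat)^{-1}$ has finite support on each line. It is supported on finitely many lines, so it is a Laurent polynomial. The same holds for $\Psi(X_e)y\Psi(X_e)^{-1}=(S^\sharp)^{-1}xS^\sharp$, and hence for $y'$ by~\eqref{eq:signs}. Moreover $x'S_{\Pi'}=S^\flat y\Psi(X_{-e})=S_{\Pi'}y'$.

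On our line, $S^\flat y$ and $xS^\sharp$ are Laurent polynomials $p^\flat$ and $p^\sharp$. We have
$$
xS_\Pi=\Psi(v^k\xi)p^\flat=\Psi(v^{-k}\xi)p^\sharp,\qquad x'S_{\Pi'}=\Psi(v^k\xi^{-1})p^\flat .
$$
If $k\ge0$, take $p=p^\flat$. If $k<0$, take $p=p^\sharp$ and use~\eqref{eq:cancel}. The last assertions follow from~\eqref{eq:line}, because $\Psi(v^{|k|}\xi^{\pm1})$ is convergent and $\equiv1$, and the pairing on a line is $\CT(f(\xi)f'(\xi^{-1}))$.
\end{proof}

\section{Pure gauge theories and abelianization}

\subsection{The Toda seed and its dyons}
For $i\in I$ and $k\in\Z$ we call $\gamma_{i,k}=(-\alpha_i^\vee,k\alpha_i)$ a \emph{dyon}, and $k/d_i$ its \emph{time}. We have
\begin{equation}\label{eq:dyons}
(\gamma_{i,k},\gamma_{j,l})=\Big(\frac k{d_i}-\frac l{d_j}\Big)B(\alpha_i^\vee,\alpha_j^\vee),
\end{equation}
so simultaneous dyons commute. The map $L$ decreases times by $1$. The seed of the pure theory is
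$$
\Pi_G=\{\gamma_{i,0},\,-\gamma_{i,-1}\}_{i\in I}=\{(-\alpha_i^\vee,0),\,(\alpha_i^\vee,\alpha_i)\}_{i\in I}.
$$
For real $t$ put $\Pi_t=\{\gamma_{i,k_i},-\gamma_{i,k_i-1}\}_{i\in I}$ with $k_i=\lceil td_i\rceil$. By~\eqref{eq:dyons}, the positive mutation at an earliest dyon $\gamma_{i,k_i}$ replaces $k_i$ by $k_i+1$ and changes nothing else. So mutating at the dyons in order of time carries $\Pi_0=\Pi_G$ through the seeds $\Pi_t$, and $\Pi_{\pm1}=L^{\mp1}\Pi_G$.

For an interval $J$, let $Z_J$ be the product of $\Psi(X_\gamma)$ over the dyons with time in $J$, with time increasing from left to right. Put $Z_+=Z_{[0,\infty)}$ and $Z_-=Z_{(-\infty,0)}$. Let $\widehat\Dc$ be the algebra of series $\sum h_mD_m$ with rational coefficients, supported on finitely many translates of $-\Qrm^\vee_+$. By the \emph{expansion at $0$} or \emph{at $\infty$} we mean the expansion of the coefficients in powers of the $w^{\alpha_i}$ or of the $w^{-\alpha_i}$.

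\begin{lemma}\label{lem:Z}
The products $Z_+$ and $Z_-$ are the expansions, at $0$ and at $\infty$ respectively, of elements of $\widehat\Dc$. The denominators of their coefficients are products of binomials $1-cw^n$ with $0\ne n\in\Qrm_+$. In $\widehat\Dc$ we have $Z_-Z_+=1$.
\end{lemma}

\begin{proof}
We have $Z_+=Z_{[0,1)}L^{-1}(Z_+)$ and $Z_-=L(Z_-)Z_{[-1,0)}$. These relations express $(1-y^{\pm\iota(\beta)})Z_\pm[-\beta]$ through the symbols at smaller $\beta\in\Qrm_+^\vee$, and the first two claims follow by induction. They also show that $Z_-Z_+$ is $L$-invariant. As $L$ multiplies the symbol at $-\beta$ by $y^{-\iota(\beta)}$, all symbols with $\beta\ne0$ vanish.
\end{proof}

\subsection{Embedding into the quantum torus}
Define mutually inverse automorphisms of $\widehat\Dc$ by
$$
F(a)=Z_+a^\natural Z_+^{-1},\qquad \Ab(x)=\kappa\big(CZ_+^{-1}xZ_+C^{-1}\big).
$$
Since $L$ commutes with $a\mapsto a^\natural$, we have
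\begin{equation}\label{eq:FL}
L^{-1}F(La)=Z_{[0,1)}^{-1}F(a)Z_{[0,1)},\qquad F(La)=Z_{[-1,0)}^{-1}L(F(a))Z_{[-1,0)}.
\end{equation}
The cluster chamber of $\Pi_G$ is
$$
\Cf=\{g\in\La\mid(g,e)\ge0\text{ for }e\in\Pi_G\}=\{(\la,\nu)\mid0\le\ha{\alpha_i^\vee,\nu}\le\ha{\alpha_i,\la}\text{ for }i\in I\}.
$$
For $g\in\Cf$ we put $A_g=\Ab(X_g)$. To show that $A_g\in\Dres$, we begin with the rank one case. Let $G_i$ be the Levi subgroup with roots $\pm\alpha_i$, let $\kappa_i$ and $C_i$ be the analogues of $\kappa$ and $C$ for $G_i$, and put $Z^i_k=\Psi(X_{\gamma_{i,k}})\Psi(X_{\gamma_{i,k+1}})\cdots$.

\begin{lemma}\label{lem:rk1}
If $(g,\gamma_{i,k})\ge0\ge(g,\gamma_{i,k-1})$, then $\kappa_i\big(C_i(Z_k^i)^{-1}X_gZ_k^iC_i^{-1}\big)\in\Dres(G_i)$.
\end{lemma}

\begin{proof}
We drop the index $i$ and put $\delta=(0,\alpha)$, so that $\gamma_{l+1}=\gamma_l+\delta$ and $(\delta,\gamma_l)=2$. Adjoin $v^{1/2}$ to the scalars, and the vectors $(\alpha^\vee/2,0)$ and $\delta/2$ to $\La$. This does not affect the proof that $\Dres$ is an algebra. Let $g_l=-\gamma_l/2$. By assumption, $g$ is a nonnegative integral combination of $g_k$ and $g_{k-1}$, plus a vector $g'$ orthogonal to all $\gamma_l$. The monomial $X_{g'}$ is fixed by our map and lies in $\Dres$. So it suffices to treat $g_k$ and $g_{k-1}$.

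Put $H_l=X_{-\delta/2}+X_{\gamma_l-\delta/2}+X_{\delta/2}$. If $(\gamma',\gamma)=1$, then $\Psi(X_\gamma)^{-1}X_{\gamma'}\Psi(X_\gamma)=X_{\gamma'}+X_{\gamma'+\gamma}$. This gives $\Psi(X_{\gamma_l})^{-1}H_l\Psi(X_{\gamma_l})=H_{l+1}$, and so $Z_k^{-1}H_kZ_k=h$, where $h=w^{\alpha/2}+w^{-\alpha/2}$. Direct multiplication shows that
\begin{align*}
v^{-1/2}H_kX_{g_k}-v^{1/2}X_{g_k}H_k&=(v^{-1}-v)X_{g_{k-1}},\\
v^{1/2}H_kX_{g_{k-1}}-v^{-1/2}X_{g_{k-1}}H_k&=(v-v^{-1})X_{g_k}.
\end{align*}
As $h$ is invariant, the first relation reduces us to $g_k$. Let $h_L$ and $h_R$ denote left and right multiplication by $h$. The two relations show that $x=Z_k^{-1}X_{g_k}Z_k$ is killed by
$$
(v^{1/2}h_L-v^{-1/2}h_R)(v^{-1/2}h_L-v^{1/2}h_R)+(v-v^{-1})^2 .
$$
On the symbol at $m$, this operator is multiplication by a Laurent polynomial whose coefficient of $y^\alpha$ is nonzero unless $m_\alpha=\pm1$. So $x$ consists only of its terms of order zero and one in the dyons:
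$$
x=X_{g_k}+\sum_{j\ge1}\frac{v^j-v^{-j}}{v-v^{-1}}X_{-g_k+j\delta}.
$$
The coefficients in the sum have generating function $y^\alpha(1-vy^\alpha)^{-1}(1-v^{-1}y^\alpha)^{-1}$. Conjugation by $C$ multiplies the two symbols of $x$ by $(1-vy^{-\alpha})^{\mp1}$. We obtain
$$
\kappa(CxC^{-1})=q^{1/2}\Big(\frac1{1-w^{-\alpha}}X_{g_k}+\frac1{1-w^\alpha}X_{-g_k}\Big),
$$
which is invariant and satisfies~\eqref{eq:R}.
\end{proof}

\begin{prop}\label{prop:Ag}
For $g\in\Cf$ we have $A_g\in\Dres$.
\end{prop}

\begin{proof}
Fix $i$, and move all factors $\Psi(X_{\gamma_{i,k}})$ in $Z_+$ to the left. This gives
$$
Z_+=Z_0^i\prod_{j\ne i,\ l\ge0}\Psi\big((Z_k^i)^{-1}X_{\gamma_{j,l}}Z_k^i\big),
$$
where the product keeps its order, and $\gamma_{i,k}$ is the first dyon with index $i$ to the right of $\gamma_{j,l}$. Then $(k-1)/d_i\le l/d_j\le k/d_i$. By~\eqref{eq:dyons}, Lemma~\ref{lem:rk1} applies to $\gamma_{j,l}$ with this $k$. It also applies to $g$ with $k=0$.

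Grade series by the quotient of $\La$ by the span of the $\gamma_{i,k}$. Each homogeneous component of the expansion at $0$ of
$$
b=\kappa_i(C_iZ_+^{-1}X_gZ_+C_i^{-1})
$$
is then a finite sum of products of elements of $\Dres(G_i)$. We claim that $b$ itself is $s_i$-invariant, satisfies~\eqref{eq:R} for $\alpha_i$, and has no poles along any other divisor $w^{\alpha_i}=c$. Each of these statements involves finitely many coefficients of $b$. By Lemma~\ref{lem:Z}, we can clear all their denominators that are not functions of $w^{\alpha_i}$ by an $s_i$-invariant product of binomials $1-cw^n$ with $n\notin\Q\alpha_i$. After this multiplication they are finite sums of homogeneous components, and the claim follows.

The element $A_g$ is obtained from $b$ by applying $\kappa\kappa_i^{-1}$ and conjugating by $C/C_i$. Both are $s_i$-invariant, so by Lemma~\ref{lem:res}(2) $A_g$ has the same three properties. This holds for every $i$. In particular $A_g$ is $W$-invariant. Its support lies in a translate of $-\Qrm^\vee_+$, so it is finite.

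Every polar divisor of $A_g$ is a component of some $\{w^n=c\}$ with $0\ne n\in\Qrm_+$, and the set of these divisors is $W$-stable. Hence $Wn\subset\Qrm_+\cup-\Qrm_+$. Take $n'\in Wn\cap\Qrm_+$ of minimal height, and $i$ with $\ha{\alpha_i^\vee,n'}>0$. Then $s_in'\in-\Qrm_+$, so $n'$ is a multiple of $\alpha_i$. Thus every polar divisor is conjugate to one of those considered above.
\end{proof}

\begin{prop}\label{prop:F}
We have $F(\Dres)\subset\Tbb$.
\end{prop}

\begin{proof}
Write $F(a)=\sum c_mD_m$. Suppose some $c_m$ is not a Laurent polynomial, and take a maximal such $m$. Let $x=\sum_{m'>m}c_{m'}D_{m'}\in\Tbb$. Choose $g=(\la,\nu)$ so deep in $\Cf$ that $\la+m$ is dominant and all monomials of $X_gx$ have exponents in $\Cf$. By Proposition~\ref{prop:Ag}, $a'=A_ga-\Ab(X_gx)$ lies in $\Dres$. The coweight $\la+m$ is maximal in the support of $F(a')=X_g(F(a)-x)$. So it is maximal in the support of $a'^\natural=Z_+^{-1}F(a')Z_+$, with the same coefficient. By Lemma~\ref{lem:res}(3), $c_m$ is a Laurent polynomial, a contradiction.

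Expanding $Z_+a^\natural Z_+^{-1}$ at $0$ shows that the exponents of all $c_m$ lie in a fixed finite union of translates of $\Qrm_+$. We can also expand $F(a)=Z_-^{-1}a^\natural Z_-$ at $\infty$. There each factor $D_{-\alpha_i^\vee}$ comes with a strictly negative power of $w^{\alpha_i}$. The two expansions of the Laurent polynomial $c_m$ agree, so $c_m=0$ for all but finitely many $m$.
\end{proof}

\subsection{The DT transformation}
Put $S_0=C'\sigma(C)=\prod_{\alpha>0}(w^\alpha;q^2)(q^2w^\alpha;q^2)$, and write $S_G$ for $S_{\Pi_G}$.

\begin{theorem}\label{thm:DT}
The seed $\Pi_G$ has a Donaldson--Thomas transformation of length $\sum_id_i$. Moreover $S_G=Z_+S_0\,\sigma(Z_-)$, and
\begin{equation}\label{eq:spherical}
F(\rho(a))\,S_G=S_G\,\sigma(F(a))\qquad\text{for }a\in\Dres.
\end{equation}
\end{theorem}

\begin{proof}
The series $S=Z_+S_0\sigma(Z_-)$ is supported on $\La^+_{\Pi_G}$. Expand $Z_-F(a)=a^\natural Z_-$ at $\infty$ and apply $\sigma$. This gives $\sigma(Z_-)\sigma(F(a))=\sigma(a^\natural)\sigma(Z_-)$, with $\sigma(a^\natural)$ expanded at $0$. By~\eqref{eq:L} we have $\rho(a)^\natural=S_0\sigma(a^\natural)S_0^{-1}$. Together these prove~\eqref{eq:spherical} with $S$ in place of $S_G$.

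Let $*$ denote the action of $-w_0$, where $w_0\in W$ is the longest element. It permutes simultaneous dyons and commutes with $F$, and it agrees with $\sigma$ on $W$-invariant operators. So $\rho(A_g)=L(A_{g^*})$ for $g\in\Cf$, and~\eqref{eq:FL} gives
$$
SX_{-g}S^{-1}=F(\rho(A_g))=Z_{[-1,0)}^{-1}X_{Lg^*}Z_{[-1,0)}.
$$
The second equality holds in the skew field of fractions of $\Tbb$. The series $Z_{[-1,0)}^{-1}$ is the product of the factors attached to the $\sum d_i$ negative mutations leading from $\Pi_0$ back to $\Pi_{-1}$. Perform the same sequence with coherent signs, obtaining a seed $\Pi'$ and a product of factors $\Psi'$. By~\eqref{eq:signs}, conjugation by $Z_{[-1,0)}^{-1}$ equals $\Ad_{\Psi'}\circ\varphi$, for an isometry $\varphi$ of $\La$ with $\varphi(\Pi_{-1})=\Pi'$. Hence
$$
SX_{-g}S^{-1}=\Psi'X_{\varphi Lg^*}\Psi'^{-1},
$$
where both $S$ and $\Psi'$ are supported on $\La^+_{\Pi_G}$. Comparing lowest terms gives $\varphi Lg^*=-g$ on $\Cf$, and so on $\La$. Therefore $\Pi'=\varphi L(\Pi_G)=-\Pi_G$. Furthermore $\Psi'^{-1}S$ commutes with all monomials, and the skew form is nondegenerate, so $S=\Psi'$. By Theorem~\ref{thm:known}(2), $\Psi'=S_G$.
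\end{proof}

\section{The spectrum generator in the presence of matter}

Adjoin to $\La$ central vectors $\zeta_\ell$, $\ell\in\Sigma$, with $X_{\zeta_\ell}=z_\ell$ generic masses. Define
$$
\Pi_{G,N}=\Pi_G\sqcup\{e_\ell\}_{\ell\in\Sigma},\qquad e_\ell=(0,\mu_\ell)+\zeta_\ell,
$$
and let $S_{G,N}$ be the spectrum generator of this seed. It is a power series in the $z_\ell$. Since each $z_\ell$ has weight $1$ under the scalars, we can specialize the masses to characters of $T_F$, and we keep the same notation for the result.

\begin{theorem}\label{thm:matter}
We have $S_{G,N}=Z_+\bPsi_NS_0\,\sigma(Z_-)=F(\bPsi_N)S_G$.
\end{theorem}

\begin{proof}
Write $\Pi=\Pi_{G,N}$. Setting all $z_\ell$ to zero in $S_\Pi$ gives $S_G$. So $Q=S_\Pi S_G^{-1}$ has the form $1+\sum_{\zeta\ne0}z^\zeta Q_\zeta$. Mutate both $\Pi$ and its subset $\Pi_G$ at a vector $e$ of the subset, with sign $\eps$. By Theorem~\ref{thm:known}(1), the corresponding ratio of spectrum generators becomes
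\begin{equation}\label{eq:Qmut}
\Psi(X_{\eps e})^{-\eps}\,Q\,\Psi(X_{\eps e})^{\eps}.
\end{equation}
The same applies to further mutations of the subset. We must show that $f=Z_+^{-1}QZ_+$ equals $\bPsi_N$.

\emph{Step 1: $f$ involves only $w$ and $z$.}
We have $(e_\ell,\gamma_{i,k})=\ha{\alpha_i^\vee,\mu_\ell}\le0$, so positive mutations at dyons do not change $e_\ell$. The mutations with times in $[0,1)$ therefore take $\Pi$ to $L^{-1}\Pi$, and~\eqref{eq:Qmut} gives $Z_{[0,1)}^{-1}QZ_{[0,1)}=L^{-1}(Q)$. It follows that $L^{-1}(f)=f$. But $f$ is supported on $\La_\Pi^+$, and the $L$-orbit of a vector $(m,n)+\zeta$ of this semigroup leaves it unless $m=0$.

\emph{Step 2: the coefficients $f_\zeta$ of $z^\zeta$ are $W$-invariant Laurent polynomials.}
Apply the Donaldson--Thomas transformation of $\Pi_G$ to $\Pi$. The resulting seed is $-\Pi_G\sqcup\{e'_\ell\}$ with $e'_\ell\in e_\ell+\Z\Pi_G$. By~\eqref{eq:Qmut}, the new ratio is $Q'=S_G^{-1}QS_G$. It is supported on the semigroups of both the old and the new seed. Hence each $Q'_\zeta$ is supported on the intersection of a translate of $\La^+_{\Pi_G}$ with a translate of $-\La^+_{\Pi_G}$, and so $x=\sigma(Q'_\zeta)$ lies in $\Tbb$.

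By Theorem~\ref{thm:DT} and Step 1 we have $Q'=\sigma(Z_-)^{-1}f\sigma(Z_-)$. Thus $\sigma(f_\zeta)$ is the expansion at $\infty$ of $Z_-xZ_-^{-1}=Z_+^{-1}xZ_+$. This element is therefore supported at $m=0$. Its top coefficient is that of $x$, so it is a Laurent polynomial, and $\Ab(x)=\sigma(f_\zeta)$. For $g$ deep in $\Cf$, Proposition~\ref{prop:Ag} shows that both $A_g$ and $A_g\sigma(f_\zeta)=\Ab(X_gx)$ are $W$-invariant. Hence so is $f_\zeta$.

\emph{Step 3: computation of $f$.}
We have $S_\Pi=Z_+fS_0\sigma(Z_-)$. Let $\gamma=(0,n)+\zeta\in\La^+_\Pi$, with $n$ antidominant and $\zeta\ne0$. The functional $(\cdot\,,\gamma)$ is nonnegative on all dyons and vanishes on the exponents of $fS_0$. So the middle factor of $S_\Pi$ for $\gamma$ is $s_0=Z'fS_0Z''$, where $Z'$ and $Z''$ do not involve $z$. The monomial $X_\gamma$ does not occur in commutators of series supported on $\gamma^\perp$. Thus it has the same coefficient in $\log s_0$ and in $\log f$. By Definition~\ref{def:S}, the antidominant monomials of $\log f$ are those of $\sum_\ell\log\Psi(z_\ell w^{\mu_\ell})$. The same is true of $\log\bPsi_N$, and both series are $W$-invariant. Hence $f=\bPsi_N$.
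\end{proof}

\section{The infrared formula}

\subsection{Norms of cluster monomials}
Let $d$ be a positive integer with $d\ge d_i$ for all $i$, and put $\tau=1/(2d)$. Consider the subcone of $\Cf$
$$
\Cf'=\Big\{(\la,\nu)\;\Big|\;\big|\ha{\alpha_i^\vee,\nu-\tau\iota(\la)}\big|\le\tfrac\tau4B(\la,\alpha_i^\vee)\text{ for }i\in I\Big\}.
$$
It is rational and of full dimension. We write $g\to\infty$ if $g\in\Cf'$ and the distance from $g$ to the boundary of the corresponding real cone tends to infinity. In that case $\ha{\alpha_i,\la}\to\infty$ for all $i$.

\begin{lemma}\label{lem:norm}
\leavevmode
\begin{enumerate}
\item For $g\in\Cf'$, the norm $M(g)=\ha{A_g,A_g}$ has nonnegative valuation, and $M(g)\to1$ as $g\to\infty$.
\item For dominant $\la$ and antidominant $\nu$, the element $a_{\la,\nu}=v^{-\ha{\la,\nu}}A_{(\la,0)}\chi_\nu(w)$ satisfies $\Phi(a_{\la,\nu})\equiv\be_{\la,\nu}$.
\end{enumerate}
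\end{lemma}

\begin{proof}
Let $g=(\la,\nu)\in\Cf$. By Lemma~\ref{lem:Z} we have $A_g^\natural=Z_-X_gZ_+$. We compute its symbol at a \emph{dominant} coweight $m=\la-\beta$ by expanding all the dilogarithms. This expands $Z_-$ at $\infty$ and $Z_+$ at $0$. We will see that the resulting series converges. Multiplying by the denominators then shows that it represents the rational function $A_g^\natural[m]$.

A term of the series is given by multiplicities $n_\gamma$ of the dyons. Write $t_\gamma$ for the time of $\gamma$ and $-\alpha_\gamma^\vee$ for its first component, so that $\sum n_\gamma\alpha_\gamma^\vee=\beta=\sum\beta_i\alpha_i^\vee$. The term has valuation $\sum\beta_i+E$, where
$$
E=\sum_{t_\gamma<t_{\gamma'}}n_\gamma n_{\gamma'}(\gamma,\gamma')+\sum_{t_\gamma\ge0}n_\gamma(g,\gamma)-\sum_{t_\gamma<0}n_\gamma(g,\gamma).
$$
Take $s\in\{0,\tau\}$ and put $\eta=\nu-s\iota(\la)$. Then $(g,\gamma)=(t_\gamma+s)B(\la,\alpha_\gamma^\vee)+\ha{\alpha_\gamma^\vee,\eta}$. Define
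$$
\beta(u)=\sum_{t_\gamma>u}n_\gamma\alpha^\vee_\gamma\quad\text{for }u>-s,\qquad
\beta(u)=\sum_{t_\gamma<u}n_\gamma\alpha^\vee_\gamma\quad\text{for }u<-s,
$$
and let $\beta_+$ and $\beta_-$ be the analogous sums over $t_\gamma\ge0$ and $t_\gamma<0$. By~\eqref{eq:dyons}, the first sum in $E$ is $-\int B(\beta(u),\beta-\beta(u))\,du$. The other two add up to $\int B(\la,\beta(u))\,du+\ha{\beta_+-\beta_-,\eta}$. Therefore
$$
E=\int_{\mathbb R}\Big(B(m,\beta(u))+B(\beta(u),\beta(u))\Big)du+\ha{\beta_+-\beta_-,\eta}.
$$
Since $m$ is dominant, the integrand is nonnegative, and it is at least $1$ wherever $\beta(u)\ne0$. So $E\to\infty$ with the largest $|t_\gamma|$ that occurs, which proves convergence.

We have $\beta(u)=\beta_-$ on $(-2s,-s)$ and $\beta(u)=\beta_+$ on $(-s,0)$. So the integral is at least
$$
s\big(B(m,\beta)+B(\beta_+,\beta_+)+B(\beta_-,\beta_-)\big)\ge s\big(B(m,\beta)+\tfrac12B(\beta,\beta)\big)\ge\tfrac s2B(\la,\beta).
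$$
The product in~\eqref{eq:Phi} has valuation $0$. We conclude that
\begin{equation}\label{eq:bound}
\val\Phi(A_g)[\la-\beta]\ge\sum_i\beta_i\Big(1+\tfrac s2B(\la,\alpha_i^\vee)-\big|\ha{\alpha_i^\vee,\eta}\big|\Big).
\end{equation}

For (1), take $s=\tau$. The right side of~\eqref{eq:bound} is at least $\frac\tau4B(\la,\beta)$, so the symbols with $\beta\ne0$ tend to $0$ uniformly as $g\to\infty$. The symbol at $\la$ is $y^\nu$ times the product in~\eqref{eq:Phi}, and that product tends to $1$.

For (2), take $g=(\la,0)$ and $s=0$. Then~\eqref{eq:bound} and~\eqref{eq:Phi} give $\Phi(A_g)\equiv\be_{\la,0}$. Right multiplication by $\chi_\nu$ multiplies the symbol at $m$ by $\chi_\nu(v^my)$. For a dominant $m\le\la$ and a weight $n$ of $\chi_\nu$ we have $\ha{m,n}\ge\ha{m,\nu}\ge\ha{\la,\nu}$. For $m=\la$, the weights attaining equality are those of $\chi^\la_\nu$.
\end{proof}

\subsection{A Plancherel theorem}
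Let $\HIR$ be the space of convergent series $\sum_{\gamma\in\La}x_\gamma X_\gamma$, with the form $\ha{x,x'}=\CT(x\sigma(x'))=\sum x_\gamma x'_\gamma$.

\begin{theorem}\label{thm:planch}
There is a unitary isomorphism $\Omega\colon\HUV\to\HIR$ with $\Omega(\Phi(a))=F(a)S_G$ for all $a\in\Dres$.
\end{theorem}

\begin{proof}
Put $\psi(a)=F(a)S_G$, which is for now a formal series. The map $\psi$ is injective, and by~\eqref{eq:spherical}
\begin{equation}\label{eq:bimod}
\psi(c\,a\,\rho(c'))=F(c)\,\psi(a)\,\sigma(F(c')).
\end{equation}

\emph{Step 1: an orthonormal family.}
For $\gamma\in\La$ and $g$ with $g,g+\gamma\in\Cf'$, define
$$
\omega_\gamma^g=v^{(\gamma,g)}A_{g+\gamma}\,\rho(A_g),\qquad\text{so that}\qquad\psi(\omega_\gamma^g)=X_\gamma X_gS_GX_{-g}.
$$
Using~\eqref{eq:adj} twice, together with $A_gA_{g'}=v^{(g,g')}A_{g+g'}$, we get
$$
\ha{\omega_\gamma^g,\omega_\gamma^{g'}}=v^{(\gamma,g+g')}\ha{A_{g'}A_{g+\gamma},A_gA_{g'+\gamma}}=M(g+g'+\gamma).
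$$
So the squared norm of $\omega_\gamma^g-\omega_\gamma^{g'}$ is $M(2g+\gamma)-2M(g+g'+\gamma)+M(2g'+\gamma)$. By Lemma~\ref{lem:norm}(1) this tends to $0$. Hence $\omega_\gamma=\lim_{g\to\infty}\Phi(\omega_\gamma^g)$ exists in $\HUV$, and $\ha{\omega_\gamma,\omega_\gamma}=1$.

Let $h\in\Cf'$, and let $c\in\Dres$ with $F(c)=\sum c_\delta X_\delta$. This sum is finite by Proposition~\ref{prop:F}. For $g$ deep in $\Cf'$ we have
\begin{gather}
c\,\omega_\gamma^g=\sum_\delta c_\delta v^{(\delta,\gamma)}\omega^g_{\gamma+\delta},\qquad
\omega_\gamma^g\,\rho(c)=\sum_\delta c_\delta v^{(\delta,\gamma)}\omega^{g+\delta}_{\gamma-\delta},\label{eq:act}\\
A_h\,\omega_\gamma^g\,\rho(A_h)=v^{2(h,\gamma)}\omega_\gamma^{g+h},\label{eq:eig}
\end{gather}
as one sees by applying $\psi$. The operator $a\mapsto A_ha\rho(A_h)$ is symmetric by~\eqref{eq:adj}. Letting $g\to\infty$ in~\eqref{eq:eig} gives $(v^{2(h,\gamma)}-v^{2(h,\gamma')})\ha{\omega_\gamma,\omega_{\gamma'}}=0$. Since $\Cf'$ spans $\La$, the $\omega_\gamma$ are orthonormal.

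\emph{Step 2: the coordinates of $\Phi(a)$ are the coefficients of $\psi(a)$.}
Put $\widehat\psi(a)=\sum_\gamma\ha{\Phi(a),\omega_\gamma}X_\gamma$. By~\eqref{eq:adj} and~\eqref{eq:act}, the map $\widehat\psi$ also satisfies~\eqref{eq:bimod}. So it suffices to show that $\widehat S=\widehat\psi(1)$ equals $S_G$.

The constant term of $\widehat S$ is $\lim\ha{1,A_g\rho(A_g)}=\lim M(g)=1$. By~\eqref{eq:eig}, for $h\in\Cf'$ we have
$$
v^{2(h,\gamma)}\widehat S_\gamma=\ha{\Phi(\omega_0^h),\omega_\gamma}.
$$
The right side has nonnegative valuation, since $\omega_0^h$ has squared norm $M(2h)$. Replacing $h$ by its multiples, we see that $\widehat S_\gamma=0$ unless $(h,\gamma)\ge0$ for all $h\in\Cf'$. Thus $\widehat S$ is supported on the dual cone of $\Cf'$. This is a pointed rational cone containing $\Pi_G$, so the product $S_G^{-1}\widehat S$ is defined. By~\eqref{eq:bimod}, both $S_G$ and $\widehat S$ satisfy~\eqref{eq:spherical}. Hence $S_G^{-1}\widehat S$ commutes with $\sigma(F(A_g))=X_{-g}$ for all $g\in\Cf$, and so it equals $1$.

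\emph{Step 3: completeness.}
We show that each $\be_{m,n}$ is congruent to some $\omega_\gamma$. Choose $k\ge0$ such that $\nu=n-k\iota(m)$ is antidominant, and put $a=L^k(a_{m,\nu})$. The map $L$ multiplies the symbol at $m'$ by $y^{\iota(m')}$. So Lemma~\ref{lem:norm}(2) gives $\Phi(a)\equiv\be_{m,n}$.

The lowest term of
$$
\psi(a_{m,\nu})=v^{-\ha{m,\nu}}X_{(m,0)}Z_+\chi_\nu Z_+^{-1}S_G
$$
is $X_{(m,\nu)}$, with coefficient $1$. All its coefficients have nonnegative valuation, by Step 2. For any $b\in\Dres$, formula~\eqref{eq:FL} shows that $L^{-1}\psi(Lb)$ is obtained from $\psi(b)$ by the mutations leading from $\Pi_0$ to $\Pi_1$. Proposition~\ref{prop:mut} applies to them, by~\eqref{eq:spherical}. It shows that modulo $q^{1/2}$ the coefficients of $\psi(a)$ are a permutation of those of $\psi(a_{m,\nu})$. So $\ha{\Phi(a),\omega_\gamma}\equiv1$ for some $\gamma$. Then $\Phi(a)-\omega_\gamma$ has squared norm $\equiv0$, and hence $\omega_\gamma\equiv\be_{m,n}$.

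By successive approximation, every $x\in\HUV$ is now a convergent sum $\sum_\gamma\ha{x,\omega_\gamma}\omega_\gamma$. So $\Omega(\omega_\gamma)=X_\gamma$ defines a unitary isomorphism, and $\Omega(\Phi(a))=\psi(a)$ by Step 2.
\end{proof}

\subsection{The main theorem}
Let $\HIR^F$ be the space of convergent series in the $z^\zeta X_\gamma$, with the pairing $\CT(x\sigma(x'))$. Then $\Omega$ extends linearly to a unitary isomorphism $\HUV^F\to\HIR^F$.

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group, $N$ a representation of $G$, and $S=S_{G,N}$.
\begin{enumerate}
\item For every $a\in\Dres^N$, and in particular for every $a\in\Acr_{G,N}$, the series $F(a)S$ converges and equals $\Omega(\Phi_N(a))$. Hence
$$
\Ic(a)=(q^2;q^2)^{2r}\,\CT\big(F(a)\,S\,\sigma(S)\big).
$$
The map $\Phi_N(a)\mapsto F(a)S$ preserves pairings, and the $K$-span of $F(\Acr_{G,N})S$ is dense in $\HIR^F$.
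\item Let the masses be generic, and let $\Pi'$ be any seed obtained from $\Pi_{G,N}$ by mutations. For $a\in\Dres^N$, let $F'(a)$ be the corresponding transform of $F(a)$. Then $F'(a)$ is a Laurent polynomial, $F'(a)S_{\Pi'}$ converges, and the formula for $\Ic(a)$ holds with $F'$ and $S_{\Pi'}$ in place of $F$ and $S$.
\item Decompose $N$ into irreducible $G\times T_F$-modules $V$, with lowest weights $\nu_V$ and masses $z_V$. Then
$$
S=1+q\Big(\sum_{e\in\Pi_G}X_e+\sum_Vz_VX_{(0,\nu_V)}\Big)+O(q^2).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem~\ref{thm:matter} we have $F(a)S=F(a\bPsi_N)S_G$. The coefficient of each monomial $z^\zeta$ in $a\bPsi_N$ lies in $\Dres$. Applying Theorem~\ref{thm:planch} to these coefficients gives $F(a)S=\Omega(\Phi_N(a))$. All the claims now follow from Lemma~\ref{lem:matter}.

(2) By~\eqref{eq:conjN}, the element $b=\rho^{-1}(\bPsi_N^{-1}a\bPsi_N)$ lies in $\Dres[z^{\pm1}]$. By~\eqref{eq:spherical},
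$$
F(a)S=F(\bPsi_N)F(\rho(b))S_G=S\,\sigma(F(b)).
$$
So Proposition~\ref{prop:mut} applies to $F(a)S$ and to each $z^\zeta S$, and it can be iterated. Changing the sign of a mutation only applies an isometry $T_e$ of the lattice.

(3) The coefficient of $q^2$ in $\prod_{\alpha\in\Delta}(q^2w^\alpha;q^2)^2$ is $-2\sum_{\alpha\in\Delta}w^\alpha$, whose average over the maximal compact subgroup of $G$ is $2|I|$. So Theorem~\ref{thm:planch} gives $\ha{S_G,S_G}=1+2|I|q^2+O(q^4)$. The constant term of $S_G$ and its $2|I|$ terms $q(1-q^2)^{-1}X_e$ already account for this. Hence all its other coefficients are $O(q^2)$. Similarly, $F(\chi_\nu)S_G$ has squared norm $1+O(q^2)$ and contains $X_{(0,\nu)}$ with coefficient $1$, so it is $X_{(0,\nu)}+O(q)$. It remains to use $\bPsi_N=1+q\sum_Vz_V\chi_{\nu_V}+O(q^2)$ and the fact that $\Omega$ preserves valuations.
\end{proof}

\begin{remark}
Suppose that each irreducible summand of $N$ has at most one Weyl orbit of nonzero weights, and that $T_F$ scales the summands independently. This covers all quivers, with or without 1-cycles. Then the masses entering $\eu_m$ are already generic, so part (2) applies to all of $\Acr_{G,N}$. For other $N$, we have proved the formula in the mutated seeds only for $\Dres^N$ with generic masses and for its specializations. These include $\Ic(1)$ and all Wilson lines.
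\end{remark}

\begin{example}
Let $G=SL_2$. Then $\Pi_G$ is the Kronecker quiver, and $S_G=\Psi(X_{(\alpha^\vee,\alpha)})\Psi(X_{(-\alpha^\vee,0)})$. For $N=0$ and $a=1$, Theorem~\ref{thm:main} is the identity
$$
(q^2;q^2)^2\sum_{j,k\ge0}\frac{q^{2j+2k+4jk}}{(q^2;q^2)_j^2(q^2;q^2)_k^2}=\Ic(1)=1+q^4+\cdots
$$
considered in~\cite{CS16}. For the adjoint representation, $\Pi_{G,N}$ is the Markov quiver together with an isolated vertex. It has no Donaldson--Thomas transformation, but the theorem applies, with $S=F\big(\Psi(zw^\alpha)\Psi(z)\Psi(zw^{-\alpha})\big)S_G$.
\end{example}

\end{document}
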